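\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Pp}{\mathrm P}
\newcommand{\E}{\mathrm E}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\gh}{\mathfrak g}
\newcommand{\ee}{\mathbf e}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}

\title{Near critical scaling relations for long-range percolation\\ below the upper critical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the scaling relations $\gamma=\gamma'=\beta(\delta-1)$ and $\nu=\nu'$, in the form of estimates up to constants, for long-range percolation on $\Z^d$ with kernel $\|x\|^{-d-\alpha}$ and $d/3<\alpha<1$. On $\Z$, this is the whole range below the upper critical dimension in which the transition is continuous. The proof carries the pivotal switches of Duminil-Copin, Manolescu and Tassion over to a model with neither planarity nor duality.
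\end{abstract}

\section{Introduction}

Fix $d\ge1$ and $0<\alpha<1$. Put $J(x):=\|x\|_2^{-d-\alpha}$ for $x\in\Z^d\setminus\{0\}$ and $J(0):=0$. Under $\Pp_\la$, each pair $\{x,y\}\subset\Z^d$ is an open edge with probability $1-e^{-\la J(x-y)}$, independently of the other pairs. We call $\la J(x-y)$ the \emph{intensity} of the edge. Let $\cK_x$ be the cluster of $x$, let $\cK:=\cK_0$, and set
\[
\theta(\la):=\Pp_\la[|\cK|=\infty],\qquad \chi(\la):=\E_\la[|\cK|\,;|\cK|<\infty].
\]
The critical point $\la_c$ is positive and finite \cite{NS86}, and one has $\theta(\la_c)=0$ \cite{Ber02} and $\chi(\la_c)=\infty$ \cite{AN84}. The critical exponents are defined, when they exist, by
\begin{align*}
\Pp_{\la_c}[|\cK|\ge n]&=n^{-1/\delta+o(1)},&\theta(\la_c+\eps)&=\eps^{\beta+o(1)},\\
\chi(\la_c-\eps)&=\eps^{-\gamma+o(1)},&\chi(\la_c+\eps)&=\eps^{-\gamma'+o(1)},
\end{align*}
as $n\to\infty$ and $\eps\searrow0$. The exponents $\nu$ and $\nu'$ describe in the same way the divergence of the correlation length below and above $\la_c$. Scaling theory predicts
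\begin{equation}\label{eq:widom}
\gamma=\gamma'=\beta(\delta-1),\qquad \nu=\nu'.
\end{equation}
Kesten \cite{Kes87} proved these relations for planar Bernoulli percolation, and his theory was extended to planar FK-percolation in \cite{DM20}. A relation of the same kind is proved in \cite{ABMT26} for hierarchical lattices.

The long-range model is below its upper critical dimension when $\alpha>d/3$. Write
\[
a:=\tfrac{d-\alpha}2,\qquad b:=\tfrac{d+\alpha}2,\qquad\text{so that } a+b=d\text{ and }b-a=\alpha .
\]
Building on \cite{Hut21,Hut22,BB24,Hut24}, Hutchcroft \cite[Theorem II.1.1]{Hut25} showed that
\begin{equation}\label{eq:tail}
\Pp_{\la_c}[|\cK|\ge n]\asymp n^{-a/b}\quad\text{for $n\ge1$, when }d/3<\alpha<1.
\end{equation}
Thus $\delta=b/a$. The same paper proves the scaling relations $\gamma=(2-\eta)\nu$ and $\Delta=\nu d_f$, which involve only $\la\le\la_c$. Above $\la_c$, much is understood at a fixed parameter (see \cite{MK26} and its references), and one has the inequalities $2/\delta\le\beta\le1$ \cite{New87,AB87}. To our knowledge, none of the identities in \eqref{eq:widom} was known in this regime. We prove all of them.

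We use the following correlation length. A \emph{scale} is an element of $\{1,2,4,\dots\}$, and $|x|$ is the supremum norm. Let $\chi_r(\la)$ be the mean size of the cluster of $0$ once the edges $\{x,y\}$ with $|x-y|>r$ are removed. In the appendix we fix a constant $A\ge2$ such that
\begin{equation}\label{eq:A}
2A^{-1}r^\alpha\le\chi_r(\la_c)\le\tfrac12Ar^\alpha\qquad\text{for every scale }r.
\end{equation}
Then $L(\la)$ is the smallest scale $r$ for which $\chi_r(\la)\notin[A^{-1}r^\alpha,Ar^\alpha]$, and $L(\la_c)=\infty$.

\begin{theorem}[Scaling relations]\label{thm:main}
Assume $d/3<\alpha<1$ and let $\delta=b/a$. For $0<\eps\le\la_c/2$,
\[
\theta(\la_c+\eps)^{-(\delta-1)}\asymp\chi(\la_c+\eps)\asymp\chi(\la_c-\eps).
\]
More precisely, $L(\la_c+\eps)\asymp L(\la_c-\eps)$ and, if $L$ denotes either of these lengths,
\[
\chi(\la_c-\eps)\asymp L^\alpha,\qquad\theta(\la_c+\eps)\asymp L^{-a},\qquad \E_{\la_c+\eps}[|\cK|^k;|\cK|<\infty]\asymp L^{kb-a}
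\]
for every integer $k\ge1$, the constants in the last estimate depending on $k$.
\end{theorem}

Hence if one of $\beta,\gamma,\gamma',\nu,\nu'$ exists, then all of them exist and \eqref{eq:widom} holds. As in \cite{Kes87}, existence itself is not proved. The theorem covers $1/3<\alpha<1$ on $\Z$, where the transition becomes discontinuous at $\alpha=1$ \cite{AN86}, and $2/3<\alpha<1$ on $\Z^2$. It says nothing about $\alpha\ge1$.

The two sides of $\la_c$ are compared through a two-arm probability. For a scale $N$, let $\T=(\Z/(2N+1)\Z)^d$, on which $J(x)$ and $|x|$ are computed from the representative of $x$ in $[-N,N]^d$. Add two \emph{ghost} vertices to obtain $V=\T\cup\{\gh,\gh'\}$, and consider percolation on $V$ with intensities
\[
Q(x,y)=\la J(x-y),\qquad Q(x,\gh)=Q(x,\gh')=N^{-b},\qquad Q(\gh,\gh')=0\qquad(x,y\in\T).
\]
The ghosts replace two opposite sides of a rectangle, and $\mathcal C_N:=\{\gh\lr\gh'\}$ is our crossing event. With $\ee=(1,0,\dots,0)$, define
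\[
\pi_N^y(\la):=\Pp_\la[0\lr\gh,\ y\lr\gh',\ \gh\nlr\gh'],\qquad \pi_N:=\pi_N^{\ee},\qquad\Pi_N:=N^d\pi_N.
\]

\begin{theorem}[Stability below the correlation length]\label{thm:stab}
Let $d\ge1$ and $0<\alpha<1$. For $\la\in[\la_c/2,2\la_c]$ and every scale $N<L(\la)$,
\begin{equation}\label{eq:stab}
\pi_N(\la)\asymp\pi_N(\la_c).
\end{equation}
If $\la\ne\la_c$, then $L(\la)$ is finite and
\begin{equation}\label{eq:kesten}
|\la-\la_c|\,L(\la)^d\,\pi_{L(\la)}(\la_c)\asymp1.
\end{equation}
\end{theorem}

The guiding idea is due to Duminil-Copin, Manolescu and Tassion \cite{DMT21}. A small box acts as a switch for a crossing at a larger scale, and polynomially many switches are pivotal. The variations of crossing probabilities are therefore summable over the scales below the correlation length. Their switches are bounded by primal and dual paths, which do not exist here. In their place, we let the two ghost clusters outside a box serve as the ghosts of that box, and measure their strength by a weighted volume. Unlike \cite{DMT21}, we do use Russo's formula. The bound on a logarithmic derivative in Section~\ref{sec:stab} and the induction over scales in Section~\ref{sec:glue} follow Kesten's scheme.

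\paragraph{Organization of the paper} Section~\ref{sec:stab} reduces Theorem~\ref{thm:stab} to two propositions, which are proved in Sections~\ref{sec:switch} and~\ref{sec:glue}. Section~\ref{sec:main} proves Theorem~\ref{thm:main}, and is the only place where \eqref{eq:tail} and the hypothesis $\alpha>d/3$ are used. The appendix collects a priori estimates, mostly adapted from earlier work.

\paragraph{Some general notation} We always take $\la\in[\la_c/2,2\la_c]$. Unless indicated, the positive constants $c,C$ and those implicit in $\asymp$ depend only on $d$ and $\alpha$. Put $\La_s(z):=\{x:|x-z|\le s\}$, $\La_s:=\La_s(0)$ and $g(x):=(1+|x|)^{-2a}$. Functions of vertices are extended to sets by summation. On the torus, $*$, $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ denote convolution, scalar product and $\ell^1$ norm over $\T$, ghosts excluded. The cluster of $x$ \emph{in} $U$ is formed using only edges with both ends in $U$. We fix $\kappa$ such that $2\la_c\sum_{|x|>r}J(x)\le\kappa r^{-\alpha}$ for $r\ge1$.

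We use freely the Harris and BK inequalities and Russo's formula \cite{Gri99}, as well as the classical facts that $1/\chi_r$ is continuous and that $\chi_r$ may be differentiated by Russo's formula where it is finite \cite{AN84,Gri99}. We also need two results valid for independent bond percolation on any finite graph. The first is Gladkov's inequality \cite[Theorem 1.1]{Gla24}:
\begin{equation}\label{eq:glad}
\Pp[x\lr y\lr z]^2\le8\,\Pp[x\lr y]\,\Pp[y\lr z]\,\Pp[x\lr z].
\end{equation}
Its sharpness in our regime was shown in \cite{Hut25}. The second is Hutchcroft's universal tightness theorem \cite[Theorem 2.2]{Hut21}. Let $\cK_{\max}$ be a largest cluster, and call $\mathsf M:=\min\{n\in\mathbb N:\Pp[|\cK_{\max}|\ge n]\le1/e\}$ its \emph{typical size}. With universal constants, for every vertex $x$ and $u\ge1$,
\begin{equation}\label{eq:tight}
\Pp[|\cK_{\max}|<\mathsf M/u]\le C/u,\qquad \Pp[|\cK_x|\ge u\mathsf M]\le Ce^{-cu}\,\Pp[|\cK_x|\ge\mathsf M].
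\end{equation}

\section{Proof of Theorem~\ref{thm:stab}}\label{sec:stab}

In Sections~\ref{sec:stab} to~\ref{sec:glue}, $N<L(\la)$ is a scale and we work on $V$ unless stated otherwise.

For real $s\in[1/4,N/2]$, call $\La_s$ and $\T\setminus\La_s$ the two \emph{sides}. Let $\varrho_s(x)\ge1$ be the distance from $x\in\T$ to the side not containing it, and set
\[
\hat w_s(x):=\frac{s^b}{(s+|x|)^{2b}},\qquad w_s(x):=\hat w_s(x)\max\Big\{1,\frac s{\varrho_s(x)}\Big\}^\alpha,\qquad\partial_\eta:=\{x\in\T:\varrho_s(x)\le\eta s\}.
\]
At each ghost, set $\hat w_s=w_s=(s/N)^b$. A \emph{domain} of radius $s$ is either an \emph{inner} domain $\La_s(z)$, equipped with the translated weights, or the \emph{outer} domain $V\setminus\La_s$. We also allow the outer domain $\{\gh,\gh'\}$, of radius $N$. The \emph{charge} of a subset $K$ of a domain is $w(K):=w_s(K)$. Note that $|K|\le Cs^bw(K)$ in an inner domain.

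Let $K,K'$ be the clusters of $0$ and $y$ in $\La_s$, and let $G,G'$ be the clusters of $\gh$ and $\gh'$ in $V\setminus\La_s$. Define
\begin{gather*}
I_s^y:=\E[w(K)w(K');K\ne K'],\qquad O_s:=\E[w(G)w(G');G\ne G'],\\
D_s:=s^d\sum_{0<|y|\le s/2}J(y)I_s^y .
\end{gather*}
The quantities $I_s^y$ and $D_s$ do not depend on $N\ge2s$, and $O_N=1$. One should read $O_s$ as the probability that $\La_s$ is a pivotal switch, and $D_s$ as the rate at which this switch opens when $\la$ increases.

The first proposition compares the variations of crossing probabilities at different scales.

\begin{proposition}\label{prop:scales}
We have $\frac{d}{d\la}\Pp_\la[\mathcal C_N]\asymp\Pi_N$, and $\Pi_N\le C\Pi_{N/2}$ if $N\ge2$. For scales $n$,
\begin{align}
\Pi_n&\le C(n/N)^c\,\Pi_N&&\text{if }n\le N,\label{eq:Pi}\\
D_n&\le C(n/N)^c\,\Pi_N&&\text{if }2\le n\le N/2.\label{eq:D}
\end{align}
\end{proposition}

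After integration, this says that below the correlation length the increments of $\Pp_\la[\mathcal C_n]$ are at most $C(n/N)^c$ times those of $\Pp_\la[\mathcal C_N]$. It is the counterpart of \cite[Proposition 2.1]{DMT21}. The second proposition glues the inside of a switch to its outside.

\begin{proposition}\label{prop:glue}
Let $y\ne0$ and let $t,s$ be scales with $2|y|\le t\le s/2$ and $s\le N$. Then
\begin{equation}\label{eq:QM}
I_t^y\,O_s\le C(s/t)^{2b}\,\pi_N^y.
\end{equation}
If moreover $t<4|y|$, then
\begin{equation}\label{eq:QM0}
t^{-2a}\,O_s\le C(s/t)^{2b}\,\pi_N^y.
\end{equation}
\end{proposition}

We also need some a priori bounds. For a subset $K$ of a domain $U$, let
\[
\mu_K(x):=Q(K,x)\mathbf 1_{x\in\T\setminus U}.
\]
For subsets of two disjoint domains, define the \emph{energy}
\[
\cE(K_1,K_2):=Q(K_1,K_2)+\langle\mu_{K_1},g*\mu_{K_2}\rangle .
\]
For subsets of the same domain, the term $Q(K_1,K_2)$ is omitted. Two domains of radii $s_1,s_2$ are \emph{separated} if at least one is inner and their intersections with $\T$ are at distance at least $\frac14\max\{s_1,s_2\}$. The distance to the empty set is infinite. The next lemma is proved in the appendix.

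\begin{lemma}\label{lem:apriori}
The following hold, with $1/4\le s\le N/2$ in (i) and (ii).
\begin{enumerate}
\item[(i)] $\Pp[x\lr y\text{ in }\T]\le C_0\,g(x-y)$. The cluster of $0$ in $\La_s$ has mean size at least $cs^\alpha$.
\item[(ii)] The edges from $x\in\T$ to the other side have total intensity at most $Cs^aw_s(x)$. Moreover $w_s(\partial_\eta)\le C\eta^{1-\alpha}s^a$ for $0<\eta\le1$, and
\[
g*\hat w_s\le Cs^{-a},\qquad g*w_s\le Cs^{-a}\log(2+s/\varrho_s),\qquad\langle w_s,g*w_s\rangle\le C.
\]
\item[(iii)] Let $K$ lie in a domain $U$ of radius $s$. Then $\|\mu_K\|\le Cs^aw(K)$, and $g*\mu_K(x)\le Cs^{-a}w(K)$ for $x$ at distance at least $s/4$ from $U\cap\T$. For subsets of separated domains, $\cE(K_1,K_2)\le Cw(K_1)w(K_2)$.
\item[(iv)] Let $U'$ be a subset of a domain, containing at most one ghost. The cluster $K$ in $U'$ of any given vertex satisfies $\E[w(K)^2]\le C\,\E[w(K)]$.
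\end{enumerate}
\end{lemma}

Let $Y,Y'$ be the charges of the two clusters $K,K'$ in the definition of $I_s^y$ or of $O_s$. On $\{K\neq K'\}$ and given $K'$, the set $K$ is a cluster in the complement of $K'$. Applying (iv), and then exchanging the roles of the two clusters, we get
\begin{equation}\label{eq:second}
\E[Y(1+Y)Y'(1+Y');K\ne K']\le C\,\E[YY';K\ne K'].
\end{equation}

To \emph{reveal} a cluster in a domain is to condition on the edges of the domain that touch it. All other edges remain independent. A path is \emph{free} if its edges are open and unrevealed, and its inner vertices lie in $\T$ and outside the revealed clusters. By (i) and a union bound, two revealed clusters are joined by a free path with conditional probability at most $C\cE(K_1,K_2)$. Similarly,
\[
p_K(x):=\mathbf 1_{x\in K}+C_0\,(g*\mu_K)(x)\mathbf 1_{x\in\T}
\]
bounds the conditional probability that $x$ belongs to $K$, or is a vertex of $\T$ outside the revealed clusters that is joined to $K$ by a free path.

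\begin{proof}[Proof of Theorem~\ref{thm:stab}]
\emph{Step 1: the logarithmic derivative.} Since $\pi_N\asymp1$ for $N<32$, assume $N\ge32$. We show that
\begin{equation}\label{eq:logder}
\Big|\frac{d\pi_N}{d\la}\Big|\le C\,\Pi_N\,\pi_N.
\end{equation}
Suppose that opening the edge $\{z,z'\}$ changes the indicator of the event defining $\pi_N$. Up to exchanging $z$ and $z'$, the clusters then group the six relevant points in one of the patterns
\begin{equation}\label{eq:patterns}
\{0,z,\gh\}\{\ee,z',\gh'\},\qquad\{0,z\}\{z',\gh\}\{\ee,\gh'\},\qquad\{\ee,z\}\{z',\gh'\}\{0,\gh\},
\end{equation}
where different groups lie in different clusters. By Russo's formula, it suffices to bound the sum over $(z,z')$ of $J(z-z')$ times the probability of these patterns. In each of them, $0\nlr\ee$, $z\nlr z'$ and $\gh\nlr\gh'$.

Assign to $(z,z')$ the smallest scale $s\ge32$ with $z,z'\in\La_s$, and put $t=s/16$ and $s'=\min\{2s,N\}$. Call the pair \emph{short} if $s>32$ and $|z-z'|\le t/2$, and \emph{long} otherwise.

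For a short pair, the domains $\La_t$, $\La_t(z)$ and $V\setminus\La_{s'}$ are pairwise separated. Reveal in them the clusters of $0,\ee$, of $z,z'$ and of $\gh,\gh'$ respectively. These six clusters must be distinct. Contract each to a vertex. Each group in \eqref{eq:patterns} must be connected without using the revealed clusters of the other groups, and these connections occur disjointly. By BK, we may multiply their probabilities.

The members of a group lie in different domains. By Lemma~\ref{lem:apriori}(iii), a group of two clusters with charges $Y_1,Y_2$ is connected with probability at most $CY_1Y_2$. In a group of three, the first two members are connected with probability at most $CY_1Y_2(1+Y_3^2)$, since the path may pass through the third. By \eqref{eq:glad}, all three are connected with probability at most $C\prod_{i\le3}Y_i(1+Y_i)$. Every pattern therefore has conditional probability at most $C\prod_{i\le6}Y_i(1+Y_i)$. The three domains are independent, so by \eqref{eq:second} its probability is at most $CI_t^{\ee}I_t^{z'-z}O_{s'}$. Summing and using \eqref{eq:QM}, the short pairs of scale $s$ contribute at most
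\[
CD_t\,I_t^{\ee}\,O_{s'}\le CD_{s/16}\,\pi_N.
\]

For a long pair, $J(z-z')\le Cs^{-2b}$. Reveal only the clusters $K,K'$ of $0,\ee$ in $\La_t$ and the clusters $G,G'$ of the ghosts in $V\setminus\La_{s'}$, with charges $Y,Y'$ and $X,X'$. Apply BK as before, and sum freely over $z,z'\in\La_s$. Since $\sum_{z\in\La_s}g(z-x)\le Cs^\alpha$,
\[
p_K(\La_s)\le Cs^bY,\qquad p_G(\La_s)\le Cs^bX,
\]
and likewise for $K'$ and $G'$. This treats the groups of two that contain $z$ or $z'$. In the group $\{K,G,z\}$, the three pairwise connection probabilities are at most
\[
CXY,\qquad p_K(z)+CXYp_G(z),\qquad p_G(z)+CXYp_K(z).
\]
By \eqref{eq:glad} and Cauchy--Schwarz, the probability that this group is connected, summed over $z\in\La_s$, is at most $Cs^bX(1+X)Y(1+Y)$. In every pattern, $z$ and $z'$ lie in different groups and each produces a factor $s^b$. These factors cancel the bound on $J$. By \eqref{eq:second} and \eqref{eq:QM}, the long pairs of scale $s$ contribute at most $CI_t^{\ee}O_{s'}\le C\pi_N$.

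Altogether, $|d\pi_N/d\la|\le C\pi_N\sum_s(1+D_{s/16})$. By \eqref{eq:D} we have $\sum_sD_{s/16}\le C\Pi_N$. By \eqref{eq:Pi} with $n=1$, the number of scales is also at most $C\Pi_N$. This proves \eqref{eq:logder}.

\medskip
\emph{Step 2: integration.} By monotonicity and continuity, $W_N:=\{\la\in[\la_c/2,2\la_c]:N<L(\la)\}$ is a closed interval containing $\la_c$. Since $\Pp_\la[\mathcal C_N]\le1$, Proposition~\ref{prop:scales} gives $\int_{W_N}\Pi_N\,d\la\le C$. Integrating \eqref{eq:logder} now yields \eqref{eq:stab}, and in turn
\[
|\la-\la_c|\,\Pi_N(\la_c)\le C\qquad\text{for }N<L(\la).
\]
As $\Pi_N(\la_c)\to\infty$ by \eqref{eq:Pi}, $L(\la)$ is finite for $\la\ne\la_c$. Taking $N=L(\la)/2$ and using $\Pi_{2N}(\la_c)\le C\Pi_N(\la_c)$ gives the upper bound in \eqref{eq:kesten}. That bound is trivial if $L(\la)=1$.

\medskip
\emph{Step 3: the lower bound in \eqref{eq:kesten}.} Let $\la\in W_N$ and let $r\le N$ be a scale. For the model on $\Z^d$ without edges longer than $r$, Russo's formula and translation invariance give
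\[
\frac{d\chi_r}{d\la}=\sum_{|y|\le r}J(y)\,\E[|\cK_0||\cK_y|\,;0\nlr y].
\]
By BK, the terms with $|y|>r/4$ contribute at most $Cr^{-\alpha}\chi_r^2\le Cr^\alpha$. For the other terms, which exist only if $r\ge4$, reveal the clusters $K,K'$ of $0,y$ in $\La_{r/2}$. The edges from $K$ to the complement of the box have total intensity at most $Cr^aw(K)$, and $|K|+Cr^aw(K)\chi_r\le Cr^bw(K)$. By BK, the expectation is then at most $Cr^{2b}I^y_{r/2}$, so these terms contribute at most $Cr^\alpha D_{r/2}$. Hence $d\chi_r/d\la\le Cr^\alpha\Pi_N$, and by \eqref{eq:stab},
\begin{equation}\label{eq:chi}
|\chi_r(\la)-\chi_r(\la_c)|\le Cr^\alpha\,|\la-\la_c|\,\Pi_N(\la_c)\qquad\text{for }r\le N<L(\la).
\end{equation}
Now fix $\la\ne\la_c$ and take $N=L(\la)$. Let $\la'$ be the endpoint of $W_N$ between $\la_c$ and $\la$. By continuity, $\chi_r(\la')$ equals $A^{-1}r^\alpha$ or $Ar^\alpha$ for some scale $r\le N$. By \eqref{eq:A}, it differs from $\chi_r(\la_c)$ by at least $A^{-1}r^\alpha$. Applying \eqref{eq:chi} to $\la'$ gives $|\la-\la_c|\Pi_N(\la_c)\ge c$.
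\end{proof}

\section{Proof of Proposition~\ref{prop:scales}}\label{sec:switch}

This section uses Proposition~\ref{prop:glue}, whose proof does not depend on it. The torus contains about $(N/s)^d$ disjoint boxes of radius $s$, so the first estimate below says that polynomially many switches are pivotal.

\begin{lemma}\label{lem:many}
For every scale $2\le s\le N$,
\begin{equation}\label{eq:many}
(N/s)^d\,O_s\ge c\,(N/s)^c.
\end{equation}
Moreover, $\sum_yJ(y)\pi_N^y\le C\pi_N$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:scales} subject to Lemma~\ref{lem:many}]
Russo's formula and translation invariance give $\frac{d}{d\la}\Pp_\la[\mathcal C_N]=|\T|\sum_yJ(y)\pi_N^y$, which is of order $\Pi_N$ by the lemma. Next, multiply \eqref{eq:QM}, with $t=n$ and $s=2n$, by $J(y)$ and sum over $y$. This gives
\[
D_n\cdot(N/n)^dO_{2n}\le C\,\Pi_N.
\]
That is, the rate at which the crossing appears dominates the rate at which one switch opens, times the number of pivotal switches. Now \eqref{eq:D} follows from \eqref{eq:many}.

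For $2\le n\le N/2$, reveal the clusters $K,K'$ of $0,\ee$ in $\La_n$. A free path joins $K$ to $\gh$ with probability at most $N^{-b}(|K|+CN^\alpha\|\mu_K\|)\le Cw(K)$, and similarly for $K'$ and $\gh'$. By BK,
\[
\pi_N\le CI_n^{\ee}\le Cn^{-d}D_n.
\]
Applied on the torus of scale $n\ge4$, this gives $\Pi_n\le CD_{n/2}$, so \eqref{eq:Pi} follows from \eqref{eq:D}. For $N\ge8$ it also gives $\Pi_N\le CD_{N/4}\le C\Pi_{N/2}$. The remaining cases hold because $\Pi_n\asymp1$ for bounded $n$.
\end{proof}

To prove the lemma, we compare $P_s:=s^{-d}O_s$ with the contribution of long edges to the derivative of the crossing probability. It dominates the contribution of all edges longer than $s$, and it is dominated by that of the edges of length about $s$. Together these two facts force geometric growth.

\begin{claim}\label{cl:up}
For every scale $s\le N/2$, we have $\sum_{y\neq0}(s+|y|)^{-2b}\pi_N^y\le CP_s$.
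\end{claim}

\begin{proof}
Reveal the clusters $G,G'$ of the ghosts in $V\setminus\La_s$. By BK, $\pi_N^y\le\E[p_G(0)p_{G'}(y);G\ne G']$. Lemma~\ref{lem:apriori} gives $p_G(0)\le Cs^{-a}w(G)$ and
\[
\sum_{y\in\T}\hat w_s(y)p_{G'}(y)\le w(G')+Cs^{-a}\|\mu_{G'}\|\le Cw(G').
\]
Hence $\sum_y\hat w_s(y)\pi_N^y\le Cs^{-a}O_s$. Divide by $s^b$.
\end{proof}

\begin{claim}\label{cl:low}
For every scale $4\le s\le N$, we have $P_s\le C\sum_{s/8<|y|\le s/4}J(y)\pi_N^y$.
\end{claim}

\begin{proof}
The sum has at least $cs^d$ terms. In each of them, $J(y)\ge cs^{-2b}$, and $\pi_N^y\ge cs^{-2a}O_s$ by \eqref{eq:QM0} with $t=s/2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:many}]
Let $\Sigma_s$ be the sum of $P_t$ over the scales $s\le t\le N$. For $2\le s\le N/2$, the two claims give
\[
\Sigma_{2s}\le C\sum_{|y|>s/4}J(y)\pi_N^y\le CP_s.
\]
Thus $\Sigma_s=P_s+\Sigma_{2s}\ge(1+c)\Sigma_{2s}$. Since $\Sigma_N=N^{-d}$, we obtain $P_s\ge c\Sigma_{2s}\ge c(N/s)^cN^{-d}$. This is \eqref{eq:many}, which is trivial for $s=N$.

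The last assertion is trivial for $N\le4$. For $N\ge8$, Claim~\ref{cl:up} gives $\sum_yJ(y)\pi_N^y\le CO_4$, and $O_4\le C\pi_N$ by \eqref{eq:QM0} with $y=\ee$, $t=2$ and $s=4$.
\end{proof}

\section{Proof of Proposition~\ref{prop:glue}}\label{sec:glue}

In the plane, arms are kept apart by dual paths. Here they are kept apart by a bound on their energy, as the first of three lemmas shows.

\begin{lemma}\label{lem:energy}
Reveal the clusters $G,G'$ of the ghosts in an outer domain, and the clusters $K,K'$ of $0,y$ in a common inner domain or in two inner domains. Assume that the domains are disjoint and that the four clusters are distinct. Then the event $\{0\lr\gh,\,y\lr\gh',\,\gh\nlr\gh'\}$ has conditional probability at least
\[
(1-e^{-Q(K,G)})(1-e^{-Q(K',G')})\,e^{-C[\cE(K,K')+\cE(K,G')+\cE(G,K')+\cE(G,G')]}.
\]
\end{lemma}

\begin{proof}
Let $R\subset\T$ be the complement of the four clusters. It suffices that the following three conditionally independent events occur.
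\begin{itemize}
\item An edge between $K$ and $G$ is open, and so is an edge between $K'$ and $G'$.
\item All unrevealed edges between $K\cup G$ and $K'\cup G'$ are closed.
\item No cluster in $R$ has open edges to both $K\cup G$ and $K'\cup G'$.
\end{itemize}
The first event gives the two prefactors, and the second gives the terms $Q$ in the energies. For the third, put $\mu=\mu_K+\mu_G$ and $\mu'=\mu_{K'}+\mu_{G'}$. Given the clusters $S$ in $R$, its probability is
\[
\prod_S\big[1-(1-e^{-\mu(S)})(1-e^{-\mu'(S)})\big]\ge\exp\Big(-\sum_S\mu(S)\mu'(S)\Big).
\]
We used $(1-e^{-u})(1-e^{-v})\le1-e^{-uv}$, which is clear for $v\ge1$ and follows from concavity for $v\le1$. By Lemma~\ref{lem:apriori}(i), the sum has mean at most $C_0\langle\mu,g*\mu'\rangle$. Jensen's inequality concludes the proof.
\end{proof}

Let $M\ge4$. A pair of distinct clusters $K,K'$ in a domain is \emph{good} if
\[
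w(K),w(K')\le M,\qquad\cE(K,K')\le M^3,
\]
and each cluster has at most half of its charge in the layer $\partial_{1/M}$. Define $I_s^{y,*}$ and $O_s^*$ like $I_s^y$ and $O_s$, with the expectations restricted to good pairs. In the outer domain of radius $N$ there is no layer and the energy is bounded. Hence $O_N^*=O_N$ for large $M$.

The second lemma plays the role of the separation of arms.

\begin{lemma}\label{lem:sep}
For every $\zeta>0$ and all $M$ large enough in terms of $\zeta$, for scales $4\le s\le N/2$ and $0<|y|\le s/4$,
\[
I_s^y\le I_s^{y,*}+\zeta I_{s/2}^y,\qquad O_s\le O_s^*+\zeta O_{2s}.
\]
\end{lemma}

\begin{proof}
Let $(U,U_0)$ be $(\La_s,\La_{s/2})$ in the first case and $(V\setminus\La_s,V\setminus\La_{2s})$ in the second. Let $K,K'$ be the two clusters in $U$, with charges $Y,Y'$. Let $K_0,K_0'$ be the two clusters in $U_0$, with charges $Y_0,Y_0'$ relative to $U_0$. Reveal $K_0,K_0'$, which must be distinct if $K\ne K'$. Write $\Pp_0,\E_0$ for the conditional law and expectation, and put $p=p_{K_0}$, $p'=p_{K_0'}$. By BK,
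\begin{equation}\label{eq:pp}
\Pp_0[x\in K,\ x'\in K',\ K\ne K']\le p(x)p'(x')\qquad(x,x'\in U).
\end{equation}

The layer $\partial_{1/4}$, taken at radius $s$, is at distance at least a quarter of the radius of $U_0$ from $U_0\cap\T$. By Lemma~\ref{lem:apriori}(ii) and (iii),
\begin{equation}\label{eq:p}
p\le Cs^{-a}Y_0\ \text{ on }\partial_{1/4},\qquad\sum_{x\in U}\hat w_s(x)p(x)\le\hat w_s(K_0)+Cs^{-a}\|\mu_{K_0}\|\le CY_0.
\end{equation}
Since $w_s\le4\hat w_s$ outside $\partial_{1/4}$, it follows that
\begin{equation}\label{eq:wp}
\sum_{x\in U}w_s(x)p(x)\le CY_0,\qquad\sum_{x\in U\cap\partial_{1/M}}w_s(x)p(x)\le CM^{\alpha-1}Y_0.
\end{equation}
We also claim that
\begin{equation}\label{eq:Qp}
\sum_{x\in U}p(x)Q(x,z)\le CY_0\,w_s(z)\qquad(z\in\T\setminus U).
\end{equation}
For the terms with $x\in\partial_{1/4}$, use the first bound in \eqref{eq:p} and the first statement of Lemma~\ref{lem:apriori}(ii). For the other terms, one of $x,z$ lies in $\La_s$, and either $x$ is a ghost or $|x-z|\ge s/4$. Hence $Q(x,z)\le C\hat w_s(x)\hat w_s(z)$, and the second bound in \eqref{eq:p} applies.

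The same estimates hold for $p'$. Combining \eqref{eq:pp}, \eqref{eq:wp} and \eqref{eq:Qp},
\begin{align*}
\E_0[YY';K\ne K']&\le CY_0Y_0',\\
\E_0[w(K\cap\partial_{1/M})\,Y';K\ne K']&\le CM^{\alpha-1}Y_0Y_0',\\
\E_0[\cE(K,K');K\ne K']&\le CY_0Y_0'\,\langle w_s,g*w_s\rangle\le CY_0Y_0'.
\end{align*}
If $K\ne K'$ and the pair is not good, then
\[
YY'\le\frac{YY'(Y+Y')}M+\frac{\cE(K,K')}M+2w(K\cap\partial_{1/M})Y'+2Yw(K'\cap\partial_{1/M}).
\]
Take expectations, using \eqref{eq:second} for the first term. The pairs that are not good contribute at most $CM^{\alpha-1}\E[Y_0Y_0';K_0\ne K_0']$. Since $\alpha<1$, the lemma follows.
\end{proof}

The third lemma glues good pairs. Long edges allow us to do so across any number of scales, at a polynomial cost whose exponent does not depend on $M$.

\begin{lemma}\label{lem:good}
For all large $M$ there is $c_M>0$ such that, for $y,t,s$ as in Proposition~\ref{prop:glue},
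\[
\pi_N^y\ge c_M(t/s)^{2b}I_t^{y,*}O_s^*,\qquad\text{and}\qquad\pi_N^y\ge c_M(t/s)^{2b}t^{-2a}O_s^*\quad\text{if }t<4|y|.
\]
\end{lemma}

\begin{proof}
Reveal $G,G'$ in $V\setminus\La_s$ and suppose that this pair is good. Then $\hat w_s(G)\ge\frac12M^{-\alpha}w(G)$. For $x\in\La_t$ and $z\in V\setminus\La_s$ we have $Q(x,z)\ge cs^{-b}\hat w_s(z)$. Thus
\begin{equation}\label{eq:QKG}
Q(K,G)\ge c_Ms^{-b}|K|\,w(G)\qquad\text{for every }K\subset\La_t,
\end{equation}
and likewise for $G'$.

For the first bound, reveal the clusters $K,K'$ of $0,y$ in $\La_t$ and suppose that this pair is good too. The two domains are separated, so by Lemma~\ref{lem:apriori}(iii) all the intensities and energies in Lemma~\ref{lem:energy} are at most $CM^3$. By that lemma and \eqref{eq:QKG}, the event defining $\pi_N^y$ has conditional probability at least
\begin{equation}\label{eq:cond}
c_Ms^{-2b}\,|K||K'|\,w(G)w(G').
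\end{equation}
Goodness gives $|K|\ge t^b\hat w_t(K)\ge\frac12M^{-\alpha}t^bw(K)$, and likewise for $K'$. Take expectations, using the independence of the two domains.

For the second bound, put $u=|y|/4\asymp t$. Reveal instead the cluster $K$ of $0$ in $\La_u$ and the cluster $K'$ of $y$ in $\La_u(y)$. The three domains are pairwise separated, so \eqref{eq:cond} is again a lower bound provided $w(K),w(K')\le M$. By Lemma~\ref{lem:apriori}, $\E|K|\ge cu^\alpha$ and
\[
\E[|K|;w(K)>M]\le\frac{Cu^b}M\E[w(K)^2]\le\frac{Cu^b}M\E[w(K)]\le\frac{Cu^b}M\,g*w_u(0)\le\frac{Cu^\alpha}M.
\]
For large $M$ we deduce $\E[|K|;w(K)\le M]\ge cu^\alpha$. By independence, $\pi_N^y\ge c_Ms^{-2b}t^{2\alpha}O_s^*$, which is the claim since $\alpha=b-a$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:glue}]
Take $\zeta=2^{-2b-1}$ and fix $M$ large enough for all of the above. Let $t_0$ be the scale with $2|y|\le t_0<4|y|$. By BK and Lemma~\ref{lem:apriori},
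\[
I_{t_0}^y\le C\,(g*w_{t_0})(0)\,(g*w_{t_0})(y)\le Ct_0^{-2a}.
\]
Put $\tilde I_{t_0}=t_0^{-2a}$ and $\tilde I_r=I_r^{y,*}$ for $r>t_0$. Iterating Lemma~\ref{lem:sep} down to $t_0$ and up to $N$ gives
\[
I_t^y\le C\sum_{i\ge0:\,2^{-i}t\ge t_0}\zeta^i\,\tilde I_{2^{-i}t},\qquad O_s\le\sum_{j\ge0:\,2^js\le N}\zeta^j\,O^*_{2^js}.
\]
By Lemma~\ref{lem:good}, $\zeta^{i+j}\tilde I_{2^{-i}t}O^*_{2^js}\le C2^{-i-j}(s/t)^{2b}\pi_N^y$. Summing over $i$ and $j$ proves \eqref{eq:QM}. When $t=t_0$, summing over $j$ proves \eqref{eq:QM0}.
\end{proof}

\section{Derivation of Theorem~\ref{thm:main} from Theorem~\ref{thm:stab}}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $L_\pm=L(\la_c\pm\eps)$. By \eqref{eq:kesten}, $\Pi_{L_+}(\la_c)\asymp\eps^{-1}\asymp\Pi_{L_-}(\la_c)$. In view of \eqref{eq:Pi}, this forces $L_+\asymp L_-$.

Let $\la=\la_c-\eps$ and $L=L_-$. By monotonicity and \eqref{eq:A}, $\chi_L(\la)<A^{-1}L^\alpha$. Since $A\ge2\kappa$, \eqref{eq:series} gives $\chi(\la)\le2\chi_L(\la)\le CL^\alpha$. Conversely, $\chi(\la)\ge\chi_{L/2}(\la)\ge cL^\alpha$ if $L\ge2$, and $\chi(\la)\ge1$ in any case.

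From now on, $\la=\la_c+\eps$ and $L=L_+$. We first prove that
\begin{equation}\label{eq:mag}
\E_\la[1\wedge L^{-b}|\cK|]\le CL^{-a}.
\end{equation}
Let $r=L/R$, where $R$ is a large fixed power of $2$. We may assume $r\ge1$, as \eqref{eq:mag} is trivial for bounded $L$. By \eqref{eq:chi} with $N=r$, \eqref{eq:Pi} and \eqref{eq:kesten}, we can choose $R$ so that
\[
\chi_r(\la)-\chi_r(\la_c)\le CR^{-c}r^\alpha\le\frac{r^\alpha}{2(1+\kappa)}.
\]
Mark each vertex independently with probability $1-\exp(-r^{-b})$, and let $m$ be the probability that $\cK$ contains a marked vertex. It suffices to show that $m\le Cr^{-a}$, so assume $m\ge r^{-a}$.

Condition on the cluster $K$ of $0$ formed by the edges of length at most $r$. If $\cK$ contains a mark, then either $K$ does, or an open edge longer than $r$ leads from $K$ to a vertex that is connected to a mark outside $K$. Hence
\[
m\le\E_\la[1\wedge u|K|],\qquad\text{where } u:=r^{-b}+\kappa r^{-\alpha}m\le(1+\kappa)r^{-\alpha}m .
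\]
The monotone coupling of $\Pp_{\la_c}$ and $\Pp_\la$, together with \eqref{eq:tail}, gives
\[
m\le\E_{\la_c}[1\wedge u|\cK|]+u\big(\chi_r(\la)-\chi_r(\la_c)\big)\le C(r^{-\alpha}m)^{a/b}+\tfrac12m.
\]
Since $1-a/b=\alpha/b$, we obtain $m\le Cr^{-a}$, and \eqref{eq:mag} follows. In particular $\theta(\la)\le CL^{-a}$.

Next, $\chi_L(\la)>AL^\alpha$ by monotonicity and \eqref{eq:A}. By Lemma~\ref{lem:chi}, some integer $t\le CL$ satisfies the hypothesis of Lemma~\ref{lem:super}, so $\theta(\la)\ge ct^{-a}$. Comparing with the upper bound, we find $\theta(\la)\asymp L^{-a}$ and $t\asymp L$. The second conclusion of Lemma~\ref{lem:super} and \eqref{eq:mag} then give
\[
\E_\la[|\cK|^k;|\cK|<\infty]\le C_kL^{kb-a}.
\]
For the matching lower bound, take $n=c'L^b$ with $c'$ a small constant. If $n\ge1$, then by \eqref{eq:tail},
\[
\Pp_\la[n\le|\cK|<\infty]\ge\Pp_{\la_c}[|\cK|\ge n]-\theta(\la)\ge L^{-a}.
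\]
If $n<1$, then $L$ is bounded and $\Pp_\la[|\cK|=1]\ge c$ suffices. The first display of the theorem follows from the case $k=1$ and the identity $a(\delta-1)=\alpha$.
\end{proof}

\appendix
\section{Appendix}

Cutting a self-avoiding path at its edges longer than $r$ and applying BK gives
\begin{equation}\label{eq:series}
\E_\la|\cK|\le\chi_r\sum_{j\ge0}(\kappa r^{-\alpha}\chi_r)^j.
\end{equation}
The left side is infinite at $\la_c$, so $\chi_r(\la_c)\ge r^\alpha/\kappa$.

Let $\mathsf M_t$ be the typical size of the largest cluster in the cube $\{1,\dots,t\}^d$. The first lemma is a finite-size criterion for percolation. The renormalization goes back to \cite{NS86}, and the threshold $t^b$ is that of \cite{Hut22}.

\begin{lemma}\label{lem:super}
There is a constant $A_0$ such that, if $\mathsf M_t\ge A_0t^b$, then $\theta(\la)\ge ct^{-a}$ and
\[
\E_\la[|\cK|^k;|\cK|<\infty]\le C_k\,t^{kb}\,\E_\la[1\wedge t^{-b}|\cK|]\qquad(k\ge1).
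\]
\end{lemma}

\begin{proof}
Write the configuration as the union of independent configurations $\omega^-$ and $\omega^+$, where $\omega^+$ has intensities $\frac\la2J(x)\mathbf 1_{|x|>t}$ and $\omega^-$ has the remaining intensities. Fix an integer $\ell\ge2$ with $\ell^d-1\ge2\ell^b$. Put $t_j=\ell^jt$ and $n_j=B2^jt_j^b$, with $B$ a large constant. Let $q_j$ be the probability that $\omega^-$ has no cluster of size at least $n_j$ in a cube of side $t_j$.

A cube of side $t_{j+1}$ has such a cluster of size $n_{j+1}$ if all its $\ell^d$ subcubes, except possibly one, have one of size $n_j$, and these are pairwise joined. Thus
\[
q_{j+1}\le\ell^{2d}\big(q_j^2+e^{-cB^24^j}\big).
\]
By \eqref{eq:tight}, $q_0\le CB/A_0$. Choosing $B$ and then $A_0$ large, induction gives $q_j\le\frac12\ell^{-2d}e^{-2^j}$.

Let $\mathcal I$ be the union of the infinite clusters of $\omega^-$. The cubes $S_j=(t_j,2t_j]^d\cap\Z^d$ are disjoint. Joining the largest cluster in $S_i$ to the largest cluster in $S_{i+1}$ for every $i\ge j$, we get
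\[
\Pp[|\mathcal I\cap S_j|<n_j]\le\sum_{i\ge j}\big(q_i+e^{-cB^24^i}\big)\le Ce^{-2^j}.
\]
For a large fixed $j$, this gives $\theta(\la)\ge n_j/(2t_j^d)\ge ct^{-a}$.

Let $H(x)$ be the total $\omega^+$-intensity of the edges from $x$ to $\mathcal I$. If $|\mathcal I\cap S_j|\ge n_j$, then $H(0)\ge ct_j^{-b}$. Therefore $\E[H(0)^{-k}]\le C_kt^{kb}$. Let $F$ be the event that $0\notin\mathcal I$ and that the cluster $K$ of $0$ in $\Z^d\setminus\mathcal I$, for the full configuration, is finite. Then $\cK$ is finite exactly when $F$ occurs and no edge of $\omega^+$ joins $K$ to $\mathcal I$, and in this case $\cK=K$. Hence
\[
\E[|\cK|^k;|\cK|<\infty]=\E[|K|^ke^{-H(K)};F].
\]
Define $Z>0$ by letting $Z^k$ be the average of $H^{-k}$ over $K$. By Jensen's inequality, $H(K)\ge|K|/Z$, so
\[
|K|^ke^{-H(K)}\le C_k(|K|\wedge Z)^k\le C_k(1\wedge t^{-b}|K|)(t^{kb}+Z^k).
\]
By translation invariance (mass transport within $K$), the expectation of the right side on $F$ is unchanged when $Z^k$ is replaced by $H(0)^{-k}$. Now bound $|K|$ by $|\cK|$ and drop $F$. Since $|\cK|$ is increasing and $H(0)^{-k}$ is decreasing in $(\omega^-,\omega^+)$, the Harris inequality completes the proof.
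\end{proof}

Let $\tau_r$ be the two-point function on $\Z^d$ without the edges longer than $r$. For an integer $u\geq0$, let $\tau_r^u$ be its analogue for connections in $\La_u$, and let $\sigma_u$ be the mean size of the cluster of $0$ in $\La_u$, all edge lengths being allowed. Considering the first exit from $\La_u$ and applying BK, as in \cite{DT16}, gives
\begin{equation}\label{eq:simon}
\tau_r(0,z)\le\tau_r^u(0,z)+\sum_{y\notin\La_u}\Phi(y)\tau_r(y,z),\qquad\Phi(y):=\sum_{x\in\La_u,\,|x-y|\le r}\tau_r^u(0,x)\,\la J(x-y).
\end{equation}
Put $\varphi_r(u):=\sum_{y\notin\La_u}\Phi(y)$. Iterating \eqref{eq:simon} shows that $\varphi_r(u)\le\frac12$ implies $\chi_r\le2\sigma_u$. An edge $\{x,y\}$ exits $\La_u$ for at most $|x-y|$ values of $u$, and $\sum_{|x|\le r}|x|J(x)\le Cr^{1-\alpha}$. Averaging over $u$, as in \cite{BB24,Hut24}, gives for every integer $\ell\ge1$
\begin{equation}\label{eq:avg}
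\min_{u\le\ell}\varphi_r(u)\le C\ell^{-1}r^{1-\alpha}\min\{\chi_r,\sigma_\ell\}.
\end{equation}

The next proof adapts an argument of \cite{Hut22}.

\begin{lemma}\label{lem:chi}
There are constants $A_1,C_1$ such that, for every scale $r$, if $\mathsf M_t<A_0t^b$ for all integers $t\le C_1r$, then $\chi_r\le A_1r^\alpha$.
\end{lemma}

\begin{proof}
Let $2t\le C_1r$ and let $S,S'$ be disjoint adjacent cubes of side $t$. Keep the usual intensities inside each cube, and give intensity $h\in[0,h_0]$ to every edge between them, where $h_0=ct^{-2b}$. For small $c$, this model is dominated by the original one in a cube of side $2t$. Summing over its clusters $K$, set
\[
Z(h):=\E\sum_K|K\cap S|^2=\E\sum_K|K\cap S'|^2,\qquad F(h):=\E\sum_K|K\cap S||K\cap S'|\le Z(h).
\]
By \eqref{eq:tight}, $\E\sum_K|K|^4\le C\mathsf M_{2t}^2\,\E\sum_K|K|^2\le C_2t^{2b}Z$. Russo's formula and the Harris inequality give
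\[
F'\ge\E\sum_{K\ne K'}|K\cap S|^2|K'\cap S'|^2\ge Z^2-C_2t^{2b}Z.
\]
Suppose $Z(0)\ge2C_2t^{2b}$. As $Z$ is increasing, $F'\ge Z^2/2\ge(Z(0)^2+F^2)/4$ on $[0,h_0]$. The derivative of $\arctan(F/Z(0))$ is then at least $Z(0)/4$, so $h_0Z(0)\le2\pi$. In either case $Z(0)\le Ct^{2b}$.

Take $t=4\ell$. At least $\ell^d$ points $x$ satisfy $\La_\ell(x)\subset S$, so $\sigma_\ell\le C\ell^\alpha$ whenever $8\ell\le C_1r$, with $C$ independent of $C_1$. Let $C_1$ be a large multiple of $8$ and $\ell=C_1r/8$. Since $\alpha<1$, \eqref{eq:avg} provides $u\le\ell$ with $\varphi_r(u)\le\frac12$. Hence $\chi_r\le2\sigma_\ell\le A_1r^\alpha$.
\end{proof}

Since $\theta(\la_c)=0$, the two lemmas give $\chi_r(\la_c)\le A_1r^\alpha$ for every scale $r$. We fix $A:=2\max\{1,A_1,\kappa\}$, so that \eqref{eq:A} holds. No constant used so far in this appendix depends on $A$.

It remains to prove the a priori bounds. Part (i) extends the pointwise upper bound of \cite{Hut24} to all scales below the correlation length, on both sides of $\la_c$.

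\begin{proof}[Proof of Lemma~\ref{lem:apriori}]
(i) Let $r\le N$ be a scale, so that $\chi_r\asymp r^\alpha$. By \eqref{eq:avg}, there is $u\le C_3r$ with $\varphi_r(u)\le\frac12$, where $C_3\ge1$. Then $\sigma_u\ge\chi_r/2\ge cr^\alpha$. Taking the largest $r$ with $C_3r\le s$ proves the second assertion, which is trivial for $s<C_3$.

Let $T_r(v):=\sum_{|z|\ge v}\tau_r(0,z)$. By \eqref{eq:simon}, $T_r(v)\le\frac12T_r(v-u-r)$ for $v>u$, so $T_r(v)\le Cr^\alpha e^{-cv/r}$. Split a self-avoiding path from $0$ to $x\neq0$ at its longest edge, whose length lies in $(r/2,r]$ for some scale $r$. One of the two remaining pieces has displacement at least $(|x|-r)/2$. By BK, summing over scales,
\[
\tau_N(0,x)\le C\sum_{r\le N}r^{-2b}\chi_r\,T_r\big(\tfrac{|x|-r}2\big)\le C\sum_{r\le N}r^{-2a}e^{-c|x|/r}\le Cg(x)e^{-c|x|/N}.
\]
The graph $\Z^d$ with edges of length at most $N$ covers $\T$. As in \cite{BS96}, explore the cluster of $0$ in $\T$ one edge at a time, reading the state of each edge from its lift at the lift of the endpoint already reached. Different edges have different lifts, and every vertex reached is lifted into the cluster of $0$ in $\Z^d$. Therefore
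\[
\Pp[0\lr x\text{ in }\T]\le\sum_{k\in\Z^d}\tau_N(0,x+(2N+1)k)\le C_0\,g(x).
\]

(ii) The intensity from $x$ to the other side is at most $C\varrho_s(x)^{-\alpha}$, and at most $Cs^d|x|^{-2b}$ if $|x|>2s$. This gives the first statement. Next, $\hat w_s\le s^{-b}$ on $\T$ and $\|\hat w_s\|\le Cs^a$. Splitting the convolution at distance $s$ gives $g*\hat w_s\le Cs^{-a}$.

Put $v:=s^{-a}\varrho_s^{-\alpha}\mathbf 1_{\partial_1}$. Then $w_s\le v$ on $\partial_1$ and $w_s=\hat w_s$ elsewhere. Each value of $\varrho_s$ is taken by at most $Cs^{d-1}$ points of $\partial_1$, which gives the bound on $w_s(\partial_\eta)$, and also $\|w_s\|\le Cs^a$.

In a ball of radius $t\ge1$, $\varrho_s$ takes at most $Ct$ values, each at most $Ct^{d-1}$ times. Such a ball thus has $v$-mass at most $Cs^{-a}t^{2a}$, and each dyadic shell around $x$ contributes at most $Cs^{-a}$ to $g*v(x)$. The points within distance $\varrho_s(x)/2$ of $x$ contribute at most $Cs^{-a}$ in total, since $v\le Cs^{-a}\varrho_s(x)^{-\alpha}$ there. So do the points beyond distance $s$, since $\|v\|\le Cs^a$. This proves the logarithmic bound. Summing it against $w_s$, using the bounds on $w_s(\partial_{2^{-j}})$ and $\|w_s\|$, gives $\langle w_s,g*w_s\rangle\le C$.

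(iii) The bound on $\|\mu_K\|$ follows from (ii) and from $Q(\gh,\La_s)\le Cs^a(s/N)^b$. Let $s\le S\le N$, and let $x\in\T$ be at distance at least $S/12$ from $U\cap\T$. On the ball of radius $S/24$ around $x$, the values of $\mu_K$ are comparable to each other, so they are at most $CS^{-d}\|\mu_K\|$. Splitting the convolution at this ball, we find
\begin{equation}\label{eq:reg}
\mu_K(x)\le CS^{-b}w(K),\qquad g*\mu_K(x)\le CS^{-a}w(K).
\end{equation}
Now let $K_1,K_2$ lie in separated domains $U_1,U_2$, with $U_1$ inner, and let $S$ be the larger radius. By \eqref{eq:reg}, $Q(K_1,K_2)=\mu_{K_2}(K_1)\le C|K_1|S^{-b}w(K_2)\le Cw(K_1)w(K_2)$. In the sum $\sum\mu_{K_1}(x_1)g(x_1-x_2)\mu_{K_2}(x_2)$, the terms with $x_1$ at distance at least $S/12$ from $U_2\cap\T$ contribute at most $C\|\mu_{K_1}\|S^{-a}w(K_2)\le Cw(K_1)w(K_2)$. The same holds with the indices exchanged. In all remaining terms $|x_1-x_2|\ge S/12$, so $g(x_1-x_2)\le CS^{-2a}$, and the same bound results.

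(iv) The claim is trivial for the outer domain of radius $N$. Otherwise, let $\tau$ be the two-point function in $U'$, and let $K$ be the cluster of $z$. By \eqref{eq:glad} and Cauchy--Schwarz,
\begin{align*}
\E[w(K)^2]&\le\sqrt8\sum_{x,y\in U'}w(x)w(y)\sqrt{\tau(z,x)\tau(z,y)\tau(x,y)}\\
&\le\sqrt8\;\E[w(K)]\,\Big(\sum_{x,y\in U'}w(x)w(y)\tau(x,y)\Big)^{1/2}.
\end{align*}
By (i), a vertex of $\T$ is connected to the ghost of $U'$, if there is one, with probability at most $CN^{-b}\|g\|\le CN^{-a}$. By BK, $\tau(x,y)\le C_0g(x-y)+CN^{-2a}\le Cg(x-y)$ for $x,y\in U'\cap\T$. The ghost has weight at most $1$, so the last sum is at most $C\langle w_s,g*w_s\rangle+CN^{-a}\|w_s\|+1\le C$.
\end{proof}

\begin{thebibliography}{ABMT26}
\bibitem[AB87]{AB87} M.~Aizenman and D.~J.~Barsky, Sharpness of the phase transition in percolation models, \emph{Comm. Math. Phys.} 108 (1987).
\bibitem[AN84]{AN84} M.~Aizenman and C.~M.~Newman, Tree graph inequalities and critical behavior in percolation models, \emph{J. Stat. Phys.} 36 (1984).
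\bibitem[AN86]{AN86} M.~Aizenman and C.~M.~Newman, Discontinuity of the percolation density in one dimensional $1/|x-y|^2$ percolation models, \emph{Comm. Math. Phys.} 107 (1986).
\bibitem[ABMT26]{ABMT26} C.~Alves, R.~Baldasso, C.~G.~Moreira and A.~Teixeira, Percolation on hierarchical lattices, arXiv:2606.11503.
\bibitem[BB24]{BB24} J.~B\"aumler and N.~Berger, Isoperimetric lower bounds for critical exponents for long-range percolation, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 60 (2024).
\bibitem[BS96]{BS96} I.~Benjamini and O.~Schramm, Percolation beyond $\Z^d$, many questions and a few answers, \emph{Electron. Commun. Probab.} 1 (1996).
\bibitem[Ber02]{Ber02} N.~Berger, Transience, recurrence and critical behavior for long-range percolation, \emph{Comm. Math. Phys.} 226 (2002).
\bibitem[DM20]{DM20} H.~Duminil-Copin and I.~Manolescu, Planar random-cluster model: scaling relations, arXiv:2011.15090.
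\bibitem[DMT21]{DMT21} H.~Duminil-Copin, I.~Manolescu and V.~Tassion, Near critical scaling relations for planar Bernoulli percolation without differential inequalities, arXiv:2111.14414.
\bibitem[DT16]{DT16} H.~Duminil-Copin and V.~Tassion, A new proof of the sharpness of the phase transition for Bernoulli percolation and the Ising model, \emph{Comm. Math. Phys.} 343 (2016).
\bibitem[Gla24]{Gla24} N.~Gladkov, Percolation inequalities and decision trees, arXiv:2408.08457.
\bibitem[Gri99]{Gri99} G.~Grimmett, \emph{Percolation}, second edition, Springer, 1999.
\bibitem[Hut21]{Hut21} T.~Hutchcroft, Power-law bounds for critical long-range percolation below the upper-critical dimension, \emph{Probab. Theory Related Fields} 181 (2021).
\bibitem[Hut22]{Hut22} T.~Hutchcroft, Sharp hierarchical upper bounds on the critical two-point function for long-range percolation on $\Z^d$, arXiv:2202.07634.
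\bibitem[Hut24]{Hut24} T.~Hutchcroft, Pointwise two-point function estimates and a non-perturbative proof of mean-field critical behaviour for long-range percolation, arXiv:2404.07276.
\bibitem[Hut25]{Hut25} T.~Hutchcroft, Critical long-range percolation II: Low effective dimension, arXiv:2508.18808.
\bibitem[Kes87]{Kes87} H.~Kesten, Scaling relations for 2D-percolation, \emph{Comm. Math. Phys.} 109 (1987).
\bibitem[MK26]{MK26} Y.~Moreno Alonso and J.~Komj\'athy, From local giants to locality in long-range percolation, arXiv:2607.18011.
\bibitem[New87]{New87} C.~M.~Newman, Another critical exponent inequality for percolation: $\beta\ge2/\delta$, \emph{J. Stat. Phys.} 47 (1987).
\bibitem[NS86]{NS86} C.~M.~Newman and L.~S.~Schulman, One dimensional $1/|j-i|^s$ percolation models: the existence of a transition for $s\le2$, \emph{Comm. Math. Phys.} 104 (1986).
\end{thebibliography}

\end{document}
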